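\documentclass[]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage[colorlinks=false, pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dil}{\operatorname{dil}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\essinf}{\operatorname*{ess\,inf}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pme}{p_{\mathrm{ME}}}
\newcommand{\poe}{p_{\mathrm{OE}}}

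\title{Critical exponents for measure equivalence\\ of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a simply connected nilpotent Lie group $G$ is $L^p$ measure
equivalent to its associated Carnot group for every $p<1+1/e_G$, where $e_G<1$
is Cornulier's exponent. This bound is sharp: the central product of the model
filiform groups of dimensions $m>n\geq 3$ is $L^p$ measure equivalent to its
Carnot group if and only if $p<1+\frac{m-1}{n-1}$. These are the first critical
exponents in $(1,\infty)$ to be computed for nilpotent groups. It follows that
the Carnot group classifies groups of polynomial growth up to $L^p$ measure
equivalence if and only if $1\leq p\leq 2$. We also obtain $L^p$ orbit
equivalence for all $p<1/e_G$, as predicted by Delabie, Llosa Isenrich and
Tessera.
\end{abstract}

\tableofcontents

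\section{Introduction}

Gromov's measure equivalence (ME) cannot tell two infinite amenable groups
apart \cite{OW}. Asking that the cocycles of a coupling be $L^p$-integrable
produces a scale of finer relations, which retain more of the geometry of the
groups as $p$ grows. For groups of polynomial growth, this scale is understood
up to $p=1$. Austin \cite{Aus} proved that $L^1$ ME preserves the asymptotic
cone, and hence, by Pansu's theorem \cite{Pan}, the associated Carnot group
$\gr(G)$. Delabie, Llosa Isenrich and Tessera \cite{DLT} proved the converse,
and settled the range $p<1$.

Beyond $p=1$, one has to compare groups that share the same Carnot group. This
splits into two tasks:
\begin{itemize}
\item building couplings between $G$ and $\gr(G)$ that are as integrable as
possible;
\item finding obstructions that match these constructions.
\end{itemize}
Both are addressed in \cite{DLT}, but the resulting bounds never meet. In this
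paper we improve the construction for every nilpotent group, and we prove a
matching obstruction for the family of groups used there as a test case.

\subsection{Quantitative measure equivalence}

Let $G$ and $H$ be unimodular, compactly generated, locally compact second
countable groups. We write $|g|$ for the word length of $g$, or, in a connected
Lie group, for its distance to the identity in a left-invariant Riemannian
metric.

A {\bf coupling} between $G$ and $H$ is a measure space $\Omega$ with commuting
actions of $G$ and $H$, together with an $H$-equivariant isomorphism of measure
spaces $\Omega\simeq H\times X$ and a $G$-equivariant one
$\Omega\simeq G\times Y$. Here the groups carry Haar measures and act by left
translation on the first factor, and the {\bf fundamental domains} $X$ and $Y$
are standard spaces of finite, non-zero measure. In the first system of
coordinates, the action of $G$ reads
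\begin{equation}\label{eq:action}
g^{-1}\cdot(h,x)=(h\,\alpha(x,g),\,xg).
\end{equation}
This defines a measure preserving right action of $G$ on $X$ and a cocycle
$\alpha\colon X\times G\to H$, which satisfies
$\alpha(x,gg')=\alpha(x,g)\alpha(xg,g')$. A cocycle
$\beta\colon Y\times H\to G$ is defined in the same way. We speak of an
{\bf orbit equivalence} (OE) coupling when $X=Y$ and the two isomorphisms agree
on $\{1\}\times X$.

\begin{definition}
A coupling is $L^p$ if
\[\sup_{|g|\leq 1}\int_X|\alpha(x,g)|^p\,dx<\infty\quad\text{and}\quad
\sup_{|h|\leq 1}\int_Y|\beta(y,h)|^p\,dy<\infty.\]
We denote by $\pme(G,H)$, resp.\ $\poe(G,H)$, the supremum of those $p$ for
which there is an $L^p$ coupling, resp.\ an $L^p$ OE coupling, between $G$ and
$H$.
\end{definition}

\subsection{Motivation: the critical exponent of a nilpotent group}

Cornulier \cite{Cor} attaches to each simply connected nilpotent Lie group $G$
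a computable number $e_G$, which measures how far $G$ is from $\gr(G)$ (see
\S\ref{sec:laws}). It vanishes exactly when $G$ is Carnot, and it is at most
$1-1/s$ when $G$ has step $s$. The following is \cite[Theorem 1.11]{DLT}.

\begin{theorem}\label{thm:DLT}
If $G$ has step $s$, then $\poe(G,\gr(G))\geq s/(s-1+e_G)$. If the two Lie
brackets differ only in the last term of the lower central series, then
$\poe(G,\gr(G))\geq 1/e_G$.
\end{theorem}

In the other direction, central extensions are used in \cite{DLT} to give the
first finite upper bounds on $\pme(G,\gr(G))$. L\'opez Neumann and Paucar
\cite{LNP} have since shown that Betti numbers of nilpotent groups are preserved
by mutually cobounded $L^p$ couplings when $p$ is large enough.\footnote{The
preprint \cite{Das} asserts that $L^1$ ME determines the Malcev completion. This
is incompatible with Theorem \ref{thm:DLT}, as well as with our results, and we
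make no use of it.} Three questions are raised in \cite[\S1.4--1.5]{DLT}.
\begin{enumerate}
\item[(Q1)] Does the bound $\poe(G,\gr(G))\geq 1/e_G$ hold for every $G$?
\item[(Q2)] What is the value of $\pme$? No exact value in $(1,\infty)$ was
known.
\item[(Q3)] When $1<\pme<\infty$, is there a coupling at the critical exponent?
This was not known for any pair of groups.
\end{enumerate}
We answer (Q1) in general. We answer (Q2) and (Q3) for an infinite family, and
this suffices to determine the exact range of $p$ in which the classification by
Carnot groups is valid.

\subsection{Maps between F\o lner sets}

Our starting point is the method of Delabie, Koivisto and Tessera \cite{DKT}.
They obtain a coupling as a limit of maps between F\o lner sets (more generally,
between sofic approximations) that behave like coarse equivalences only with
high probability. The integrability of the coupling is then read off from the
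frequency of large jumps. In their main example, a map is defined digit by
digit, and large jumps come from long carries, which are rare.

Two features of this method matter here. First, the F\o lner sets do not have to
tile one another, as they do in \cite{DKLMT,DLT}. We can therefore use plain
boxes in exponential coordinates: we expand a point in digits for the law of
$G$, and we multiply these digits for the law of $\gr(G)$. The resulting map
jumps by $r^{e_G}$ across the walls of the boxes of size $r$, which a given edge
meets with probability about $1/r$. This accounts for the exponent $1/e_G$.

Second, and more importantly, the maps do not have to be injective. We use this
freedom to collapse a collar of width $r^{e_G}$ around each wall onto a graph.
The jumps are then confined to a set of codimension two inside the collar, and
their probability drops from $1/r$ to $r^{-e_G}/r$. This gains one full unit of
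integrability.

Our maps are compatible with one another, so we can replace the ultralimit of
\cite{DKT} by a projective limit, in the spirit of the F\o lner tiling
construction. This keeps the proof self-contained, and it covers Lie groups
without lattices.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected nilpotent Lie group that is not Carnot. Between
$G$ and $\gr(G)$ there exist:
\begin{itemize}
\item[(i)] an OE coupling which is $L^p$ for all $p<1/e_G$;
\item[(ii)] a coupling which is $L^p$ for all $p<1+1/e_G$.
\end{itemize}
\end{theorem}

Since $e_G<1$, the second exponent is always larger than $2$. Together with the
case $p<1$ treated in \cite{DLT}, the next statement classifies groups of
polynomial growth up to $L^p$ ME for all $p\leq 2$.

\begin{corollary}\label{cor:classification}
Let $1\leq p\leq 2$. Two compactly generated locally compact second countable
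groups of polynomial growth are $L^p$ ME if and only if their associated Carnot
groups are isomorphic. If these Carnot groups have step at most $s$, where
$s\geq 2$, then the same holds for $1\leq p<2+\frac1{s-1}$.
\end{corollary}

The passage from (i) to (ii) relies on the following general principle. If a
cocycle is Lipschitz beyond a random scale $\delta$, then it is cohomologous to
a cocycle that has two more moments than $\delta$.

\begin{theorem}\label{thm:collapse}
Let $G$ and $H$ be non-trivial simply connected nilpotent Lie groups. Consider a
free, measure preserving Borel action of $G$ on a standard probability space
$(X,\mu)$, and a Borel cocycle $\alpha\colon X\times G\to H$. Assume that there
are $C,q_0>0$ and a Borel function $\delta\colon X\to[1,\infty)$, belonging to
$L^q$ for all $q<q_0$, such that
\begin{equation}\label{eq:beyond}
|\alpha(x,g)|\leq C(|g|+\delta(x))\qquad\text{for all }x\in X,\ g\in G.
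\end{equation}
Then there is a Borel map $\psi\colon X\to H$ such that the cocycle
$\alpha^\psi(x,g)=\psi(x)^{-1}\alpha(x,g)\psi(xg)$ satisfies
\[\sup_{|g|\leq 1}\int_X|\alpha^\psi(x,g)|^p\,d\mu(x)<\infty
\qquad\text{for all }p<q_0+2.\]
\end{theorem}

The proof adapts two classical tools: Whitney's decomposition, and the
Federer--Fleming projection onto a skeleton from a random center \cite{FF}.

\subsection{An application}

The model filiform group $L_m$ is the simply connected Lie group whose Lie
algebra has basis $X_1,\ldots,X_m$, and non-zero brackets $[X_1,X_i]=X_{i+1}$
for $2\leq i<m$. In particular $L_2=\R^2$, and $L_3$ is the Heisenberg group.
For $m>n\geq 3$, let $G_{m,n}$ be the central product obtained from
$L_m\times L_n$ by identifying the two centers. These groups were studied in
\cite{LIPT}. The Carnot group of $G_{m,n}$ is $L_m\times L_{n-1}$, and
$e_{G_{m,n}}=\frac{n-1}{m-1}$ by \cite[Proposition 6.13]{Cor}. By
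\cite[Proposition 1.12 and Corollary 1.14]{DLT},
\[\frac{m-1}{n-1}\leq \pme(G_{m,n},L_m\times L_{n-1})\leq m.\]
Neither bound is the true value.

\begin{theorem}\label{thm:sharp}
Let $m>n\geq 3$. The groups $G_{m,n}$ and $L_m\times L_{n-1}$ are $L^p$ ME if
and only if
\[p<1+\frac{m-1}{n-1}.\]
The same is true for their lattices.
\end{theorem}

For instance, the six-dimensional groups $G_{4,3}$ and $L_4\times\R^2$ are $L^p$
ME exactly when $p<5/2$.

\begin{corollary}\label{cor:values}
For every $s\geq3$, the range $1\leq p<2+\frac1{s-1}$ in Corollary
\ref{cor:classification} is optimal. In particular, the Carnot group is a
complete invariant of $L^p$ ME for no $p>2$. Among pairs of simply connected
nilpotent Lie groups, $\pme$ takes no value in $(1,2]$, and it takes every
rational value larger than $2$.
\end{corollary}

We do not compute $\pme$ for all pairs, nor do we decide whether it is finite
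for all non-isomorphic pairs. The latter would imply the quasi-isometry
conjecture for nilpotent groups. Our results also leave $\poe$ undetermined. It
is suggested in \cite{DLT} that $\poe=\pme$, and, with reservations, that
$\poe(G,\gr(G))=1/e_G$. By Theorem \ref{thm:main}, at least one of these
equalities fails for every non-Carnot group. Which one?

\subsection{Organisation}

In \S\ref{sec:prelim} we collect the facts we need about couplings, and we
compare the laws of $G$ and $\gr(G)$. The maps between F\o lner sets and their
limit are built in \S\ref{sec:construction}, and the two cocycles are estimated
in \S\ref{sec:cocycles}. Theorem \ref{thm:collapse} is proved in
\S\ref{sec:collapse}. In \S\ref{sec:proofs} we deduce Theorem \ref{thm:main} and
Corollary \ref{cor:classification}. Finally, \S\ref{sec:central} contains the
obstruction for central products, whose proof does not use
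\S\ref{sec:construction}--\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ when $A\leq CB$ for a constant $C$ that depends only on
the data fixed in the section at hand, and $A\asymp B$ when
$A\lesssim B\lesssim A$.

\subsection{Operations on couplings}\label{sec:operations}

We use the following known facts; see \cite[Appendix A]{BFS}, \cite{DKLMT} and
\cite[\S1.1]{DLT}. For $p\geq1$, $L^p$ ME is an equivalence relation. A group is
$L^\infty$ ME to each of its cocompact lattices. A compactly generated locally
compact second countable group of polynomial growth is $L^\infty$ ME to a simply
connected nilpotent Lie group, whose Carnot group is by definition the Carnot
group of the former.

Given a coupling and a Borel map $\psi\colon X\to H$, the bijection
$(h,x)\mapsto(h\psi(x),x)$ of $H\times X$ is $H$-equivariant. It preserves the
measure, because $H$ is unimodular. By \eqref{eq:action}, this change of
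fundamental domain replaces $\alpha$ by $\alpha^\psi$, and it has no effect on
$\beta$. Thus \emph{$\alpha$ and $\beta$ can be replaced by cohomologous
cocycles, independently of each other.}

\subsection{Two group laws on one vector space}\label{sec:laws}

Let $G$ be a simply connected nilpotent Lie group of step $s$. Let $\g$ be its
Lie algebra, with lower central series $(\g^i)_{i\geq1}$. A \emph{splitting} is
a decomposition $\g=V_1\oplus\cdots\oplus V_s$ such that
$\g^i=V_i\oplus\g^{i+1}$. We write $v^{(l)}$ for the component of $v$ in $V_l$,
and $v^{(<l)}=(v^{(1)},\ldots,v^{(l-1)})$. The graded bracket is defined by
$[u,v]_0=[u,v]^{(i+j)}$ for $u\in V_i$ and $v\in V_j$.

The Baker--Campbell--Hausdorff (BCH) formula, applied to the two brackets, gives
two group laws on $\g$. We identify $G$ with $(\g,\cdot)$, and $\gr(G)$ with
$(\g,*)$. For both laws, the inverse of $v$ is $-v$ and the Lebesgue measure is
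a Haar measure. Fix a basis of each $V_l$, let $|\cdot|_\infty$ be the
corresponding supremum norm, and put
\[\|v\|=\max_l|v^{(l)}|_\infty^{1/l},\qquad \dil_t(v)=\sum_l t^lv^{(l)}.\]
Guivarc'h's estimate \cite{Gui} says that
\begin{equation}\label{eq:Gui}
1+|v|_G\asymp 1+\|v\|\asymp 1+|v|_{\gr(G)}.
\end{equation}

A \emph{bracket of weight $i$} is an element
$[v_1,[v_2,\ldots,[v_{n-1},v_n]\ldots]]$ with $v_a\in V_{i_a}$ and
$i_1+\cdots+i_n=i$. It belongs to $\g^i$, and its component in $V_i$ is the
corresponding graded bracket. Let $F_{i,l}\subset V_l$ be the span of the
$V_l$-components of all brackets of weight $i$.

\begin{definition}
The exponent of a splitting is $\max\{i/l\mid i<l,\ F_{i,l}\neq0\}$, or $0$ if
this set is empty. The exponent $e_G$ is the minimum over all splittings.
\end{definition}

Cornulier \cite{Cor} phrases this in terms of the operator that acts on $V_l$ as
multiplication by $l$, and of its failure to be a derivation. On a bracket $c$
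of weight $i$, that failure equals $\sum_l(l-i)c^{(l)}$, which leads to the
formula above. Our proofs use only the definition given here.

Until the end of \S\ref{sec:cocycles}, we assume that $e=e_G>0$, we fix a
splitting of exponent $e$, and we write $H=\gr(G)$. The next lemma is a variant
of estimates of Goodman \cite{Goo} and Cornulier \cite{Cor}. We need the error to
be measured by a left-invariant distance.

\begin{lemma}\label{lem:laws}
For all $u,v\in\g$, we have $d_H(u\cdot v,u*v)\lesssim(1+\|u\|+\|v\|)^e$.
\end{lemma}

\begin{proof}
For $i<l$, put $M_{i,l}=\sum_{i\leq j<l}F_{j,l}$. If $M_{i,l}\neq0$, then
$i\leq el$. We claim that
\begin{equation}\label{eq:M}
[V_k,M_{i,l}]_0\subset M_{i+k,l+k}.
\end{equation}
Indeed, let $y\in V_k$ and let $c$ be a bracket of weight $j$, with $i\leq j<l$.
Then
\[[y,c^{(l)}]_0=[y,c]^{(l+k)}-\sum_{j\leq j'<l}[y,c^{(j')}]^{(l+k)}.\]
The first term on the right lies in $F_{j+k,l+k}$, and the others lie in
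$F_{j'+k,l+k}$. This proves \eqref{eq:M}.

Let $r=1+\|u\|+\|v\|$. Call a vector \emph{small} if it is a sum of boundedly
many terms, each of which lies in some $M_{i,l}$ and has norm $O(r^i)$. A small
vector $y$ satisfies $\|y\|\lesssim r^e\leq r$. By \eqref{eq:M}, the graded
bracket of a small vector with a vector $y'$ such that $\|y'\|\lesssim r$ is
again small.

Expand $u\cdot v$ by the BCH formula into brackets of components of $u$ and $v$.
A bracket of weight $i$ has norm $O(r^i)$, and keeping only its component in
$V_i$ yields $u*v$. Hence $y=u\cdot v-u*v$ is small. Put $q=u*v$. Then
$q^{-1}*(q+y)$ is a Lie polynomial in $q$ and $y$, for the graded bracket, and
it vanishes when $y=0$. It is therefore a linear combination of terms
$[c_1,\ldots,[c_n,y]_0\ldots]_0$, with $n\geq0$ and $c_a\in\{q,y\}$. So it is
small, and we conclude by \eqref{eq:Gui}.
\end{proof}

Applying the lemma to the pair $(u^{-1},v)$ and using \eqref{eq:Gui}, we find
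$C\geq1$ such that, with $r=1+\|u\|+\|v\|$,
\begin{equation}\label{eq:SBE}
C^{-1}d_G(u,v)-Cr^e\leq d_H(u,v)\leq Cd_G(u,v)+Cr^e.
\end{equation}

\section{Construction of the coupling}\label{sec:construction}

\subsection{Boxes and triangular maps}

A Borel map $\tau\colon\g\to\g$ is \emph{triangular} if, for each $l$, the
vector $\tau(v)^{(l)}-v^{(l)}$ depends only on $v^{(<l)}$. Triangular maps are
bijections, they form a group, and they preserve the Lebesgue measure by
Fubini's theorem. A pointwise limit of triangular maps is triangular. By the BCH
formula,
\begin{equation}\label{eq:tri}
(u\cdot v)^{(l)}=u^{(l)}+v^{(l)}+P_l(u^{(<l)},v^{(<l)})
\end{equation}
for some polynomial map $P_l$, and similarly for $*$. So left and right
translations, for either law, are triangular.

For $k\geq0$, let $B_k$ be the set of $v\in\g$ such that, for all $l$, the
coordinates of $v^{(l)}$ lie in $[0,2^{kl})$. These boxes are our F\o lner sets.

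\begin{lemma}\label{lem:Folner}
Let $b$ be uniformly distributed in $B_k$.
\begin{itemize}
\item[(i)] For $R\geq1$, we have
$\PP\big(d_G(b,G\setminus B_k)\leq R\big)\lesssim R2^{-k}$.
\item[(ii)] For every triangular map $\tau$, we have
$\PP(\tau(b)\notin B_k)\lesssim2^{-k}\,\EE\big(1+d_G(b,\tau(b))\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $1+|g|\lesssim2^k$. Each term of the BCH expansion of
$(bg)^{(l)}-b^{(l)}$ has weight at most $l$ and involves a component of $g$.
Hence
\begin{equation}\label{eq:move}
|(bg)^{(l)}-b^{(l)}|_\infty\lesssim(1+|g|)\,2^{k(l-1)}.
\end{equation}
In (i) we may assume that $R\leq 2^k$. On the event in question, for some $l$, a
coordinate of $b^{(l)}$ is within $O(R2^{k(l-1)})$ of an endpoint of
$[0,2^{kl})$. This proves (i).

For (ii), condition on $b^{(<l)}$. Each coordinate of $b^{(l)}$ is then uniform
in $[0,2^{kl})$, and $\tau$ shifts it by a constant. So it leaves this interval
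with conditional probability at most
$\min(1,2^{-kl}|\tau(b)^{(l)}-b^{(l)}|_\infty)$. This quantity is
$\lesssim2^{-k}(1+d_G(b,\tau(b)))$: use \eqref{eq:move} if
$d_G(b,\tau(b))\leq2^k$, and the bound $1$ otherwise. Take expectations and sum
over the coordinates.
\end{proof}

Solving \eqref{eq:tri} one layer at a time, we see that each $v\in\g$ has a
unique decomposition
\[v=\lfloor v\rfloor_k\cdot\{v\}_k,\]
where $\{v\}_k\in B_k$ and, for all $l$, the coordinates of
$\lfloor v\rfloor_k^{(l)}$ lie in $2^{kl}\Z$. The first $l$ components of the
two factors depend only on the first $l$ components of $v$. Moreover, modulo
$2^{kl}$, the vector $\{v\}_k^{(l)}$ is the sum of $v^{(l)}$ and a function of
$v^{(<l)}$. It follows, by induction on $l$, that
\begin{equation}\label{eq:uniform}
\text{if $v$ is uniform in $B_{k+1}$, then $\{v\}_k$ is uniform in $B_k$.}
\end{equation}

\subsection{The sequence of maps}

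Define $\Psi_k\colon G\to H$ recursively by $\Psi_0(v)=v$ and
\[\Psi_{k+1}(v)=\lfloor v\rfloor_k*\Psi_k(\{v\}_k).\]

\begin{lemma}\label{lem:Psi}
The following hold, with constants independent of $k$.
\begin{itemize}
\item[(i)] The map $\Psi_k$ is triangular.
\item[(ii)] We have $d_H(\Psi_k(v),v)\lesssim(2^k+\|v\|)^e$ for all $v$.
Consequently, for every $K\geq1$ there is $C\geq 1$ such that, whenever
$\|u\|,\|v\|\leq K2^k$,
\[C^{-1}d_G(u,v)-C2^{ek}\leq d_H(\Psi_k(u),\Psi_k(v))\leq Cd_G(u,v)+C2^{ek}.\]
\item[(iii)] If $b=\{v\}_k$ and $bg\in B_k$, then $\{vg\}_k=bg$ and
\[\Psi_{k+1}(v)^{-1}*\Psi_{k+1}(vg)=\Psi_k(b)^{-1}*\Psi_k(bg).\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $u=\lfloor v\rfloor_k$ and $b=\{v\}_k$, and recall that $u^{(<l)}$ and
$b^{(<l)}$ are functions of $v^{(<l)}$. Assume that $\Psi_k$ is triangular. By
\eqref{eq:tri} and its analogue for $*$, both $\Psi_{k+1}(v)^{(l)}$ and
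$v^{(l)}$ differ from $u^{(l)}+b^{(l)}$ by functions of $v^{(<l)}$. This proves
(i) by induction.

Let $a_k$ be the supremum of $d_H(\Psi_k(v),v)$ over $v\in B_k$. Since
$\|u\|\lesssim2^k+\|v\|$, left-invariance and Lemma \ref{lem:laws} give
\[d_H(\Psi_{k+1}(v),v)\leq d_H(u*\Psi_k(b),u*b)+d_H(u*b,u\cdot b)
\leq a_k+O\big((2^k+\|v\|)^e\big).\]
Thus $a_{k+1}\leq a_k+O(2^{ek})$, and so $a_k\lesssim2^{ek}$, as $e>0$. The
first part of (ii) follows, and \eqref{eq:SBE} gives the second.

For (iii), note that $vg=u\cdot(bg)$ is the decomposition of $vg$ at level $k$.
The factor $u$ then cancels.
\end{proof}

\subsection{The coupling space}

Consider the space of sequences $x=(x_k)_{k\geq0}$ such that $x_k\in B_k$ and
$\{x_{k+1}\}_k=x_k$. By \eqref{eq:uniform}, it carries a unique Borel
probability measure $\mu$ under which every $x_k$ is uniform in $B_k$. Put
\[D_k(x)=d_G(x_k,G\setminus B_k),\]
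and let $X$ be the set of sequences such that $2^{-ek}D_k(x)\to\infty$. Since
$e<1$, Lemma \ref{lem:Folner}(i) and the Borel--Cantelli lemma show that
$\mu(X)=1$.

For $x\in X$ and $g\in G$, let $\kappa(x,g)$ be the least $k\geq0$ such that
$x_jg\in B_j$ for all $j\geq k$. By Lemma \ref{lem:Psi}(iii), there is a unique
$xg\in X$ such that $(xg)_k=x_kg$ for all $k\geq\kappa(x,g)$. By the same lemma,
the element
\[\alpha(x,g)=\Psi_k(x_k)^{-1}*\Psi_k(x_kg)\in H\]
does not depend on $k\geq\kappa(x,g)$. We have thus defined a free Borel right
action of $G$ on $X$, and a Borel cocycle $\alpha$.

The action preserves $\mu$. Indeed, fix $g$. As $k\to\infty$, we have
$(xg)_k=x_kg$ with probability tending to $1$, and the law of $x_kg$ is at total
variation distance $o(1)$ from the uniform law on $B_k$. By \eqref{eq:uniform},
every $(xg)_j$ is therefore uniform in $B_j$.

For each $x$, the map $\alpha(x,\cdot)$ is a pointwise limit of triangular maps.
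It is therefore a measure preserving bijection from $G$ to $H$. We denote its
inverse by $\beta(x,\cdot)$, and we put $xh=x\beta(x,h)$ for $h\in H$.

\begin{proposition}\label{prop:coupling}
The space $\Omega=H\times X$, with $H$ acting by left translation and $G$ acting
by \eqref{eq:action}, is an OE coupling with cocycles $\alpha$ and $\beta$. The
actions of $G$ and $H$ on $X$ are free, they preserve $\mu$, and they have the
same orbits.
\end{proposition}

\begin{proof}
The two actions on $\Omega$ commute and preserve the measure. Consider the
$G$-equivariant map $J\colon G\times X\to\Omega$ given by
\[J(g,x)=g\cdot(1,x)=\big(\alpha(xg^{-1},g)^{-1},\,xg^{-1}\big).\]
It is the composition of $(g,x)\mapsto(g,xg^{-1})$ and of
$(g,x)\mapsto(\alpha(x,g)^{-1},x)$, both of which are measure preserving
bijections. If $h=\alpha(x,g')$, then $J(g',xg')=(h^{-1},x)$. Hence
\[h^{-1}\cdot J(g,x)=g\cdot(h^{-1},x)=J(g\beta(x,h),xh).\]
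So the second cocycle is $\beta$. Since $H$ preserves the measure of $\Omega$
and $G$ is unimodular, this formula also shows that $H$ preserves $\mu$. The
remaining assertions hold because $\beta(x,\cdot)$ is a bijection.
\end{proof}

\section{Integrability of the two cocycles}\label{sec:cocycles}

We apply Lemma \ref{lem:Psi}(ii) at level $\kappa=\kappa(x,g)$, where both
$x_\kappa$ and $x_\kappa g$ lie in $B_\kappa$. This gives a constant $C\geq1$
such that
\begin{equation}\label{eq:alpha}
C^{-1}|g|-C2^{e\kappa}\leq|\alpha(x,g)|\leq C|g|+C2^{e\kappa}.
\end{equation}
Moreover, if $\kappa(x,g)=k+1$, then $x_kg\notin B_k$. Therefore
\begin{equation}\label{eq:wall}
\kappa(x,g)=k+1\quad\Longrightarrow\quad D_k(x)\leq|g|.
\end{equation}

\begin{proposition}\label{prop:OE}
The coupling of Proposition \ref{prop:coupling} is $L^p$ for all $p<1/e$.
\end{proposition}

\begin{proof}
Let $|g|\leq1$. By \eqref{eq:wall} and Lemma \ref{lem:Folner}(i), the event
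$\kappa(x,g)=k+1$ has probability $\lesssim2^{-k}$. By \eqref{eq:alpha}, the
integral of $|\alpha(x,g)|^p$ is at most a constant times
$\sum_k2^{(ep-1)k}$, which is finite.

To treat $\beta$, we must bound the probability that a step in $H$ crosses a
wall. Fix $h\in H$ with $|h|\leq1$; the estimates below are uniform in $h$.
Consider the triangular map $\tau_k(v)=\Psi_k^{-1}(\Psi_k(v)*h)$. Put
\[g_k(x)=x_k^{-1}\cdot\tau_k(x_k),\qquad E_k=\{x\mid\tau_k(x_k)\notin B_k\}.\]
Thus $g_k$ is the unique element such that
$\Psi_k(x_k)^{-1}*\Psi_k(x_kg_k)=h$. By Lemma \ref{lem:Psi}(iii), we have
$g_{k+1}=g_k$ outside $E_k$.

Let $y=\tau_k(x_k)$. Since $\|\Psi_k(y)\|\lesssim2^k$, the first part of Lemma
\ref{lem:Psi}(ii) gives $\|y\|\lesssim2^k+(2^k+\|y\|)^e$. As $e<1$, this forces
$\|y\|\lesssim2^k$. The second part of the same statement now gives
$|g_k|\lesssim2^{ek}$. Looking at the last index $j<k$ such that $x\in E_j$, we
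obtain
\begin{equation}\label{eq:gk}
|g_k|\lesssim1+\max_{j<k}2^{ej}\one_{E_j}.
\end{equation}
Put $S_k=1+\sum_{j<k}2^{ej}\mu(E_j)$. Lemma \ref{lem:Folner}(ii) and
\eqref{eq:gk} yield $\mu(E_k)\lesssim2^{-k}S_k$. Hence
\[S_{k+1}\leq S_k\big(1+O(2^{(e-1)k})\big).\]
It follows that $(S_k)$ is bounded, and so $\mu(E_k)\lesssim2^{-k}$. For almost
every $x$, the sequence $g_k(x)$ is therefore eventually constant, and its limit
is $\beta(x,h)$. By \eqref{eq:gk}, the integral of $|\beta(x,h)|^p$ is at most a
constant times $\sum_k2^{(ep-1)k}$.
\end{proof}

The next estimate controls all group elements at once.

\begin{proposition}\label{prop:scale}
There is a Borel function $\delta\colon X\to[1,\infty)$, belonging to $L^q$ for
all $q<1/e-1$, such that for all $x\in X$, $g\in G$ and $h\in H$,
\[|\alpha(x,g)|\lesssim|g|+\delta(x)\quad\text{and}\quad
|\beta(x,h)|\lesssim|h|+\delta(x).\]
\end{proposition}

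\begin{proof}
Let $C$ be as in \eqref{eq:alpha}, and put
\[\delta(x)=\max\Big(\{1\}\cup\{2^{ek}\mid D_k(x)\leq4C^2\,2^{ek}\}\Big).\]
This is finite by the definition of $X$. By Lemma \ref{lem:Folner}(i), the
integral of $\delta^q$ is at most a constant times $\sum_k2^{(eq+e-1)k}$, which
is finite for $q<1/e-1$.

If $\kappa(x,g)=k+1$, then \eqref{eq:wall} shows that either
$2^{ek}\leq\delta(x)$ or $2^{ek}<|g|/(4C^2)$. So in all cases, including
$\kappa=0$, we have $2^{e\kappa}\leq2\delta(x)+|g|/(2C^2)$. Now \eqref{eq:alpha}
becomes
\[\frac{|g|}{2C}-2C\delta(x)\leq|\alpha(x,g)|\leq2C|g|+2C\delta(x).\]
The upper bound is our first claim. The lower bound, applied to $g=\beta(x,h)$,
is the second.
\end{proof}

\section{A better fundamental domain}\label{sec:collapse}

This section is devoted to Theorem \ref{thm:collapse}. We equip each orbit with
the distance $d(x,xg)=|g|$, and we discard invariant null sets when convenient.
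We use two results on Borel actions and graphs.
\begin{itemize}
\item A free probability measure preserving action of $G$ has a cocompact cross
section \cite[Theorem 4.2]{KPV}. Thus, after discarding an invariant null set,
there are a Borel set $Z_0\subset X$ and $R_0\geq1$ such that $Z_0$ meets each
orbit in a uniformly discrete, $R_0$-dense subset.
\item A locally finite Borel graph has a Borel maximal independent set. A Borel
graph of bounded degree has a Borel proper coloring with finitely many colors
\cite[\S4]{KST}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
We choose a net in each orbit whose mesh near $x$ is comparable to $\delta(x)$.
We then project the orbit onto a graph spanned by this net.

\medskip
\noindent{\bf First step: making $\delta$ Lipschitz.}
Using the Haar measure of $G$, define the Borel function
\[\delta'(x)=\essinf_{g\in G}\Big(\delta(xg)+\frac{|g|}{100}\Big).\]
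It is $\frac1{100}$-Lipschitz on each orbit. Fix $x$. For almost every $g_0$,
the following holds: for every rational $c>\delta(xg_0)$, the point $g_0$ lies
in the support of the Haar measure restricted to $\{g\mid\delta(xg)<c\}$. For
such $g_0$, we have $\delta'(xg_0)\leq\delta(xg_0)$. By Fubini's theorem,
$\delta'\leq\delta$ almost everywhere. Furthermore, for all $g,g'\in G$,
\[|\alpha(x,g')|\leq|\alpha(xg,g^{-1})|+|\alpha(xg,g^{-1}g')|
\leq C|g'|+2C\big(|g|+\delta(xg)\big).\]
So \eqref{eq:beyond} holds for $\delta'$, with the constant $200C$. Replacing
$\delta$ by $\max(\delta',R_0)$, we may assume that $\delta$ is
$\frac1{100}$-Lipschitz on orbits and that $\delta\geq R_0$.

\medskip
\noindent{\bf Second step: a colored net.}
Join two distinct points $z,z'\in Z_0$ of the same orbit if
$d(z,z')\leq\delta(z)+\delta(z')$. This implies $d(z,z')\leq2.03\,\delta(z)$, so
the graph is locally finite. Let $Z$ be a Borel maximal independent set. Every
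$x$ is within $\delta(x)$ of a point of $Z_0$, and hence within
$3.06\,\delta(x)$ of a point $z\in Z$. Thus
\begin{equation}\label{eq:cover}
\text{for every $x$, there is $z\in Z$ such that }d(x,z)\leq4\delta(z).
\end{equation}

Next, join two distinct points $z,z'\in Z$ of the same orbit if
$d(z,z')\leq8(\delta(z)+\delta(z'))$. The neighbors $z'$ of $z$ satisfy
$\frac12\delta(z)\leq\delta(z')\leq2\delta(z)$. So they lie within $24\delta(z)$
of $z$, at mutual distance greater than $\delta(z)$. The ball of radius
$r\geq\frac12$ in $G$ has volume $\asymp r^Q$ for some $Q$, so this second graph
has bounded degree. Let $c\colon Z\to\{1,\ldots,N\}$ be a Borel proper coloring
of it.

Say that $z\in Z$ is \emph{near} $x$ if $d(x,z)\leq8\delta(z)$. In that case
$\frac12\delta(x)\leq\delta(z)\leq2\delta(x)$. The points near a given $x$ have
distinct colors, so there are at most $N$ of them.

\medskip
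\noindent{\bf Third step: projecting onto a graph.}
Fix a parameter $\theta\in[0,1]^N$. For $z\in Z$ and $x$ in the same orbit, let
\[\varphi_z(x)=\max\Big(0,\ 6+\theta_{c(z)}-\frac{d(x,z)}{\delta(z)}\Big).\]
Let $M_1(x)\geq M_2(x)\geq M_3(x)$ be the three largest of the numbers
$\varphi_z(x)$, counted with multiplicity and completed by zeros. By
\eqref{eq:cover}, we have $M_1(x)\geq2$. Put
\[w_z(x)=\max(0,\varphi_z(x)-M_3(x)),\qquad \Delta(x)=M_1(x)-M_3(x).\]
At most two of the weights $w_z(x)$ are non-zero, and the largest one is
$\Delta(x)$. When $\Delta(x)>0$, let $\bar w(x)$ be the probability vector
obtained by normalizing $w(x)=(w_z(x))_z$.

Choose, in a Borel way, a geodesic from $1$ to each $h\in H$. By left
translation, this gives a geodesic from any point of $H$ to any other. For
$x\in X$, define a map $f_x$ on the orbit of $x$ by $f_x(xg)=\alpha(x,g)$. We
define a second map $F_x$ on this orbit as follows.
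\begin{itemize}
\item If $\Delta(y)=0$, then $F_x(y)=f_x(y)$.
\item If $\bar w(y)$ is supported on one point $z$, then $F_x(y)=f_x(z)$.
\item If $\bar w(y)$ is supported on two points $z,z'$, with $c(z)<c(z')$, then
$F_x(y)$ is the point of the chosen geodesic from $f_x(z)$ to $f_x(z')$ at a
fraction $\bar w_{z'}(y)$ of its length.
\end{itemize}
Let $\psi(x)=F_x(x)$. The cocycle relation gives $f_x=\alpha(x,g)f_{xg}$, and
hence $F_x=\alpha(x,g)F_{xg}$. Therefore
$\alpha^\psi(x,g)=F_x(x)^{-1}F_x(xg)$. We claim that
\begin{equation}\label{eq:gradient}
|\alpha^\psi(x,g)|\lesssim\min\big(\delta(x),1/\Delta(x)\big)
\qquad\text{for all }|g|\leq1,
\end{equation}
with a constant that does not depend on $\theta$.

If $\varphi_z(x)>0$ or $\varphi_z(xg)>0$, then $z$ is near $x$. By
\eqref{eq:beyond}, we then have $|f_x(z)|\lesssim\delta(x)$. Also
$|f_x(xg)|\lesssim\delta(x)$. It follows that
$|\alpha^\psi(x,g)|\lesssim\delta(x)$, which proves \eqref{eq:gradient} when
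$\Delta(x)\leq4/\delta(x)$.

Assume now that $\Delta(x)>4/\delta(x)$. When $x$ is replaced by $xg$, each
$\varphi_z$, and hence each $M_j$, changes by at most $2/\delta(x)$. So $\Delta$
and each $w_z$ change by at most $4/\delta(x)$. In particular $\Delta(xg)>0$. At
most four weights are involved, and therefore
\[\|\bar w(x)-\bar w(xg)\|_1\leq\frac{2\|w(x)-w(xg)\|_1}{\Delta(x)}
\leq\frac{32}{\delta(x)\Delta(x)}.\]
It remains to check that
$d_H(F_x(x),F_x(xg))\lesssim\delta(x)\|\bar w(x)-\bar w(xg)\|_1$. All the
geodesics involved have length $\lesssim\delta(x)$. If the union of the two
supports has at most two elements, then both points lie on one geodesic, and the
inequality is clear. If the supports are disjoint, then the $\ell^1$-distance is
$2$, and the inequality is again clear. Otherwise the supports are $\{z,z'\}$
and $\{z,z''\}$, with $z'\neq z''$. Passing through $f_x(z)$, we bound the
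distance by a constant times $\delta(x)(\bar w_{z'}(x)+\bar w_{z''}(xg))$, and
the last factor is at most the $\ell^1$-distance. This proves
\eqref{eq:gradient}.

\medskip
\noindent{\bf Last step: choosing the parameter.}
Fix $x$, and let $\theta$ be uniformly distributed in $[0,1]^N$. Let
$0<\eps\leq1$. If $\Delta(x)\leq\eps$, then $M_3(x)\geq1$. So there are three
points $z$ near $x$ for which the numbers $6+\theta_{c(z)}-d(x,z)/\delta(z)$ are
within $\eps$ of each other. For a given triple, these numbers are independent
and uniform in intervals of length $1$, because the three colors are distinct.
The set of points near $x$ does not depend on $\theta$. Hence
\[\PP_\theta(\Delta(x)\leq\eps)\leq4N^3\eps^2.\]
For $p>2$, we deduce that
\[\EE_\theta\min\big(\delta(x),1/\Delta(x)\big)^p
\leq1+4pN^3\int_1^{\delta(x)}u^{p-3}\,du\leq C_p\,\delta(x)^{p-2},\]
where $C_p$ depends only on $p$ and $N$. The right-hand side is integrable when
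$2<p<q_0+2$. Apply Fubini's theorem along a sequence of exponents increasing to
$q_0+2$. We find that, for almost every $\theta$, the function
$\min(\delta,1/\Delta)$ belongs to $L^p(X,\mu)$ for all $p<q_0+2$. By
\eqref{eq:gradient}, the map $\psi$ associated to any such $\theta$ has the
required property.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is Proposition \ref{prop:OE}. For (ii), start with the same coupling.
By Propositions \ref{prop:coupling} and \ref{prop:scale}, Theorem
\ref{thm:collapse} applies with $q_0=1/e_G-1$ to the cocycle $\alpha$ over the
action of $G$, and also to the cocycle $\beta$ over the action of $\gr(G)$. So
each of them is cohomologous to a cocycle which is $L^p$ for all $p<1+1/e_G$. By
\S\ref{sec:operations}, these two cocycles come from a single coupling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
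By \S\ref{sec:operations}, we may assume that the two groups are simply
connected nilpotent Lie groups. If they are $L^1$ ME, then their Carnot groups
are isomorphic, by the theorems of Austin and Pansu (see
\cite[Theorem A.6]{DLT} for Lie groups). Conversely, a group $G$ of step at most
$s$ satisfies $e_G\leq1-1/s$. By Theorem \ref{thm:main}, it is $L^p$ ME to
$\gr(G)$ for $p<1+\frac s{s-1}=2+\frac1{s-1}$; this is trivial if $G$ is Carnot.
We conclude by transitivity.
\end{proof}

\section{Application to central products}\label{sec:central}

Fix $m>n\geq3$, and put
\[s=m-1,\qquad w=n-1,\qquad G=G_{m,n},\qquad H=L_m\times L_{n-1}.\]
Thus $2\leq w<s$. Let $X_1,\ldots,X_m$ and $Y_1,\ldots,Y_n$ be the standard
bases of the two factors of $G$, so that $Y_n=X_m$. Define a splitting by
placing $X_1,Y_1$ in $V_1$, $X_i$ in $V_{i-1}$ for $2\leq i\leq m$, and $Y_j$ in
$V_{j-1}$ for $2\leq j<n$. The only bracket of two basis vectors that does not
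respect this grading is $[Y_1,Y_{n-1}]=X_m$. It has weight $w$, and it is a
central element of $V_s$. Hence $\gr(G)=H$ and $0<e_G\leq w/s$.

Since the structure constants are rational, the exponentials of
$X_1,X_2,Y_1,Y_2$ generate lattices $\Gamma<G$ and $\Lambda<H$. Theorem
\ref{thm:sharp} will follow from the next statement, in which only one of the
cocycles needs to be better than integrable.

\begin{theorem}\label{thm:obstruction}
There is no $L^1$ coupling between $\Gamma$ and $\Lambda$ whose cocycle
$\alpha\colon X\times\Gamma\to\Lambda$ is $L^{1+s/w}$.
\end{theorem}

As in \cite{DLT}, we use Cantrell's theorem to locate the images of a few
elements. We state it for right cocycles, which differ from those of \cite{Can}
by inversion.

\begin{theorem}[{\cite[Theorem B]{Can}}]\label{thm:Cantrell}
Let $\alpha$ be the cocycle of an ergodic $L^1$ coupling between lattices
$\Gamma<G$ and $\Lambda<H$ in simply connected nilpotent Lie groups. There is an
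isomorphism of Lie groups $A\colon\gr(G)\to\gr(H)$ with the following property.
If $\gamma_N\in\Gamma$ and $\dil_{1/N}(\gamma_N)\to g$, then
$\dil_{1/N}(\alpha(\cdot,\gamma_N))\to A(g)$ in measure.
\end{theorem}

The obstructions of \cite{LIPT,DLT} come from the central extension $L_{m+1}$ of
$L_m$, which assigns a number to each loop. We assign to a loop a
\emph{function} of one real variable, whose integral plays the role of that
number, and we measure the set where this function is large. The gain is that a
few long edges cannot make the function large on a long interval. Endpoint
exponents were excluded in a different setting by Correia \cite{Corr}.

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Suppose that such a coupling exists. Passing to an ergodic component, we may
assume that it is ergodic \cite[Lemma 2.2]{Fur}. We normalize the measure $\mu$
on $X$ to be a probability measure. Put
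\[a=\exp X_1,\qquad c=\exp Y_1,\qquad d=\exp Y_2,\qquad z=\exp X_m.\]
The element $a$ commutes with $c$ and $d$. Let $N=j_0^w$ and $k=j_0^s$, for a
large integer $j_0$, so that $k^w=N^s$. Since $\langle c,d\rangle$ has step $w$,
the iterated commutator with $w$ entries satisfies
\[[c^k,[c^k,\ldots,[c^k,d^k]\ldots]]=z^{k^w}=z^{N^s}.\]
We may thus write $z^{N^s}=u_1\cdots u_r$, with
$u_j\in\{c^{\pm1},d^{\pm1}\}$ and $r\lesssim k$. Put $\gamma_j=u_1\cdots u_j$
for $0\leq j\leq r$. For a large integer $L$, we shall study the grid
\[v_{i,j}=a^i\gamma_j,\qquad 0\leq i\leq L,\quad0\leq j\leq r.\]
Note that $v_{i+1,j}=v_{i,j}a$ and $v_{i,j}=v_{i,j-1}u_j$.

\medskip
\noindent{\bf First step: the function of a loop.}
We identify $L_m$ with the group of pairs $(t,P)$, where $t\in\R$ and $P$ is a
real polynomial of degree less than $s$, under the law
\[(t,P)(t',P')=\big(t+t',\,P+P'(\cdot-t)\big).\]
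Here $t$ is the coordinate along $X_1$, and the center consists of the constant
polynomials. The dilations are $\dil_N(t,P)=(Nt,N^sP(\cdot/N))$. By
\eqref{eq:Gui}, we can multiply the word length of $\Lambda$ by a constant so
that the following holds: if $h\in\Lambda$ projects to $(t,P)\in L_m$, then
$|t|\leq|h|$, and the coefficient of degree $i$ of $P$ has absolute value at
most $|h|^{s-i}$.

Fix $x\in X$. Let $(t(\gamma),P_\gamma)$ be the projection of $\alpha(x,\gamma)$
to $L_m$, and let
\[\ell(\gamma,\gamma')=|\alpha(x,\gamma)^{-1}\alpha(x,\gamma')|
=|\alpha(x\gamma,\gamma^{-1}\gamma')|.\]
We have $(t,P)^{-1}(t',P')=(t'-t,(P'-P)(\cdot+t))$. Hence
$|t(\gamma')-t(\gamma)|\leq\ell(\gamma,\gamma')$, and for $\xi\in\R$,
\begin{equation}\label{eq:edge}
|P_{\gamma'}(\xi)-P_\gamma(\xi)|\leq s\,\ell(\gamma,\gamma')\,S^{s-1}
\quad\text{if }\ell(\gamma,\gamma')\leq S\text{ and }|\xi-t(\gamma)|\leq S.
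\end{equation}
To an oriented edge $(\gamma,\gamma')$ of the grid, we attach the function
\[\phi_{\gamma,\gamma'}(\xi)=
\begin{cases}
P_{\gamma'}(\xi)-P_\gamma(\xi)&\text{if }\xi>\frac12(t(\gamma)+t(\gamma')),\\
0&\text{otherwise.}
\end{cases}\]
It changes sign when the edge is reversed. Let $\Phi$ be the sum of these
functions along the boundary of the grid, oriented so that the bottom row goes
from $v_{0,0}$ to $v_{L,0}$. Then $\Phi$ is the sum of the analogous functions
$\Phi_C$ attached to the $Lr$ square cells $C$ of the grid.

\medskip
\noindent{\bf Second step: an upper bound.}
Let $\sigma_C$ be the sum of the lengths $\ell$ of the four edges of $C$. The
values of $t$ at the vertices of $C$ span an interval of length at most
$\sigma_C$. To the left of this interval, all four terms of $\Phi_C$ vanish. To
its right, they telescope to $0$. Inside it, $|\Phi_C|\leq s\sigma_C^s$ by
\eqref{eq:edge}. Given $\eta>0$, consider the set
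\[W=\{\xi\in\R\mid|\Phi(\xi)|\geq\eta N^s\}.\]
Since $\one_W\leq\sum_C\min(1,|\Phi_C|/(\eta N^s))$, we get
\[\Leb(W)\leq\sum_C\sigma_C\min\Big(1,\frac{s\,\sigma_C^s}{\eta N^s}\Big).\]
Define a function $\sigma\in L^{1+s/w}(X,\mu)$ by
\[\sigma(x)=\max_{u\in\{c^{\pm1},d^{\pm1}\}}
\big(|\alpha(x,a)|+|\alpha(xa,u)|+|\alpha(xu,a)|+|\alpha(x,u)|\big).\]
Then $\sigma_C\leq\sigma(xv)$, where $v$ is the lower left vertex of $C$. We
integrate over $x$, using the invariance of $\mu$ and the relations
$r\lesssim k$ and $N^s=k^w$. This gives
\begin{equation}\label{eq:upper}
\frac1L\int_X\Leb(W)\,d\mu\lesssim
I_k:=\int_Xk\,\sigma\min\Big(1,\frac{s\,\sigma^s}{\eta k^w}\Big)\,d\mu.
\end{equation}
Since $\min(1,y)\leq y^{1/w}$, the integrand of $I_k$ is at most
$(s/\eta)^{1/w}\sigma^{1+s/w}$. Since $w\geq2$, it tends to $0$ pointwise as
$k\to\infty$. By dominated convergence, $I_k\to0$.

\medskip
\noindent{\bf Third step: good points.}
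Let $A$ be given by Theorem \ref{thm:Cantrell}. We view it as an automorphism of
the Lie algebra $\h$ of $H$. The factor $L_{n-1}$ has step at most $s-2$, so
$\h^{s}=\R X_m$ and $\h^{s-1}=\R X_{m-1}\oplus\R X_m$. The centralizer of
$\h^{s-1}$ is the kernel of the coordinate $t$. All these subspaces are
preserved by $A$. Hence $A(a)$ has a non-zero coordinate $t=\nu$, and $A(z)$
projects to $(0,\lambda)\in L_m$ for a constant $\lambda\neq0$. Replacing $a$ by
$a^{-1}$ throughout if necessary, we may assume that $\nu>0$. We take
$\eta=|\lambda|/2$.

By Theorem \ref{thm:Cantrell}, $t(a^i)/i\to\nu$ in measure as $i\to\infty$. Now
$t(a^i)$ is a Birkhoff sum of an integrable function, so the convergence holds
almost everywhere, as $i\to\pm\infty$. We also apply Birkhoff's theorem to
$|\alpha(\cdot,a)|$. We obtain $R\geq1$ such that, with probability at least
$0.99$, the point $x$ is \emph{regular}, in the sense that
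\[|t(a^i)-\nu i|\leq\frac{\nu|i|}2+R\quad\text{for all }i\in\Z,\qquad
\sum_{i=-i'}^{i'-1}\ell(a^i,a^{i+1})\leq Ri'\quad\text{for all }i'\geq1.\]
Let $\eps>0$ be a constant, to be chosen below in terms of $R,\nu,\lambda$ and
$s$ only. Call $x$ \emph{good} if $x$ and $xz^{N^s}$ are regular, and if the
projection $(\tau,Q)$ of $\alpha(x,z^{N^s})$ to $L_m$ satisfies
\[|\tau|\leq\eps N,\qquad
|Q(\xi)-\lambda N^s|\leq\frac{|\lambda|N^s}4\quad\text{for all }\xi\in[0,1].\]
By Theorem \ref{thm:Cantrell}, $\dil_{1/N}(\tau,Q)\to(0,\lambda)$ in measure. So
when $N$ is large enough, the good points have measure at least $0.9$. We fix
such an $N$, with $N\geq1/\eps$.

\medskip
\noindent{\bf Fourth step: a lower bound.}
Put $T(x)=\sum_{j=1}^r\ell(\gamma_{j-1},\gamma_j)$, and let $\mathcal E_L$ be the
event that both $T(x)$ and $T(xa^L)$ are less than $\nu L/8-R-1$. Its
probability tends to $1$ as $L\to\infty$. Let
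\[i_0=\lceil2(R+1+\eps N)/\nu\rceil+1,\]
and assume that $L\geq4i_0$. Write $t_i=t(v_{i,0})$. We claim that
\begin{equation}\label{eq:claim}
\text{if $x\in\mathcal E_L$, $L/4\leq i\leq3L/4$ and $xa^i$ is good, then }
[t_i,t_i+1]\subset W.
\end{equation}

Let $\xi\in[t_i,t_i+1]$. The points $xv_{i,0}$ and $xv_{i,r}$ are regular, and
$|t(v_{i,r})-t_i|\leq\eps N$. So on the bottom and top rows of the grid, we have
$t>\xi$ at the vertices of index at least $i+i_0$, and $t<\xi$ at those of index
at most $i-i_0$. Moreover $t_i-t_0$ and $t_L-t_i$ are at least $\nu L/8-R$. As
$x\in\mathcal E_L$, it follows that $t<\xi$ on the whole left column, and that
$t>\xi$ on the whole right column.

Call \emph{central} the edges of the bottom and top rows that lie between the
indices $i-i_0$ and $i+i_0$. Let $\Pi$ be the part of the boundary that goes
from $v_{i,r}$ to $v_{i,0}$ through the left column. A non-central edge of $\Pi$
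contributes its full increment $P_{\gamma'}(\xi)-P_\gamma(\xi)$ to $\Phi(\xi)$.
A non-central boundary edge outside $\Pi$ contributes $0$. The full increments
along $\Pi$ add up to
\[P_{v_{i,0}}(\xi)-P_{v_{i,r}}(\xi)=-Q(\xi-t_i),\]
where $Q$ is the polynomial attached to the good point $xa^i$. Hence
$|\Phi(\xi)+Q(\xi-t_i)|$ is at most the sum of the absolute values of the
increments along the central edges.

By regularity, the central edges of each row have total length at most $Ri_0$.
At their endpoints, $|\xi-t|\leq S$, where $S=Ri_0+\eps N+1$. By
\eqref{eq:edge},
\[|\Phi(\xi)+Q(\xi-t_i)|\leq2sS^s\leq C_1(\eps N)^s,\]
where $C_1$ depends only on $R$, $\nu$ and $s$; here we used $\eps N\geq1$. We
choose $\eps$ so that $C_1\eps^s\leq|\lambda|/4$. Then
$|\Phi(\xi)|\geq|\lambda|N^s/2$, which proves \eqref{eq:claim}.

\medskip
\noindent{\bf Last step: comparing the two bounds.}
If $xa^i$ is regular and $|t_i-t_{i'}|\leq1$, then $|i-i'|\leq2(R+1)/\nu$. So
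each real number lies in at most $K=2(R+1)/\nu+1$ of the intervals in
\eqref{eq:claim}. When $L$ is large, there are at least $L/3$ indices $i$
between $L/4$ and $3L/4$. For each of them, the hypotheses of \eqref{eq:claim}
hold with probability at least $0.8$. Therefore
\[\frac1L\int_X\Leb(W)\,d\mu\geq\frac1{4K}.\]
The constant $K$ does not depend on $N$. By \eqref{eq:upper}, $I_k$ stays
bounded away from $0$ as $j_0\to\infty$. This contradicts the second step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Since $e_G\leq w/s$, Theorem \ref{thm:main} shows that $G$ and $H$ are $L^p$ ME
for all $p<1+s/w$. If they were $L^p$ ME for some $p\geq1+s/w$, then so would be
$\Gamma$ and $\Lambda$, by \S\ref{sec:operations}. This is excluded by Theorem
\ref{thm:obstruction}. Lattices in nilpotent Lie groups are cocompact, so the
statement passes to arbitrary lattices of $G$ and $H$.
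\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:values}]
For $s\geq3$, the group $G_{s+1,s}$ has step $s$. By Theorem \ref{thm:sharp}, it
is not $L^p$ ME to its Carnot group for $p\geq2+\frac1{s-1}$. This gives the
first assertion, and letting $s\to\infty$ gives the second. If $\pme(G,H)>1$,
then $\gr(G)\simeq\gr(H)$, and so $\pme(G,H)>2$ by Corollary
\ref{cor:classification}. Finally, every rational number larger than $2$ can be
written as $1+s/w$ with integers $s>w\geq2$. It is then the critical exponent of
the pair formed by $G_{s+1,w+1}$ and its Carnot group.
\end{proof}

\end{document}
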